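\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\h}{{\mathbb H}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Projections onto Bergman spaces]{Projections onto Bergman spaces of pseudoconvex domains: existence and degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32A36, 32A25, 32Q20, 32W05}

\begin{abstract}
A bounded projection from $L^p$ onto the Bergman space $A^p$ is constructed on every bounded pseudoconvex domain in $\C^n$, for all $1\le p\le2$ if $n\le4$ and for $\frac{4n-2}{2n+7}<p\le2$ if $n\ge5$. It is defined by the K\"ahler--Einstein metric, and its norm is bounded in terms of $n$ and $p$. For each $2<p<\infty$, there is a bounded pseudoconvex domain in $\C^2$ with no bounded projection onto $A^p$.
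\end{abstract}

\maketitle

\section*{Introduction}

Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, with no condition on its boundary. By \cite{ChengYau,MokYau}, $\Omega$ has a unique complete K\"ahler metric $(g_{j\bar k})$ satisfying
\begin{equation}\label{E:KE}
g_{j\bar k}=\frac{\partial^2\log J}{\partial z_j\,\partial\bar z_k},\qquad J:=\det(g_{j\bar k}).
\end{equation}
For $\lambda\ge1$, let $\bP_\lambda$ be the orthogonal projection of $L^2(\Omega,J^{1-\lambda}dV)$ onto its subspace of holomorphic functions. Thus $\bP_1$ is the Bergman projection.

Edholm and McNeal \cite{EdhMcN} discovered that on the triangle $\h_\gamma=\{|z_1|^\gamma<|z_2|<1\}$, with $\gamma$ irrational, the Bergman projection is unbounded on $L^p$ for every $p\ne2$. A bounded projection is the usual route to duality, approximation and series expansions in the Bergman space $A^p(\Omega)$. Their example therefore raises a basic question. For which $p$ does every bounded pseudoconvex domain admit {\it some} bounded projection of $L^p(\Omega)$ onto $A^p(\Omega)$?

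Below $p=2$, the operator $\bP_{2/p}$ serves:

\begin{theorem}\label{T:Main}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain and let $1\le p\le2$. If $n\ge5$, assume also that $p>\frac{4n-2}{2n+7}$. Then $\bP_{2/p}$ is a bounded projection of $L^p(\Omega)$ onto $A^p(\Omega)$, with a bound depending only on $n$ and $p$.
\end{theorem}

\noindent The spaces here are unweighted, and $\bP_{2/p}$ acts on them through its integral kernel. Above $p=2$, every candidate can fail:

\begin{theorem}\label{T:None}
Let $n\ge2$ and $2<p<\infty$. There is a bounded pseudoconvex domain $\Omega\subset\C^n$ for which no bounded linear projection of $L^p(\Omega)$ onto $A^p(\Omega)$ exists.
\end{theorem}

In dimensions $2$, $3$ and $4$ the answer to the question is thus exactly $1\le p\le2$. For $n\ge5$, the range $1\le p\le\frac{4n-2}{2n+7}$ is not settled here; see Remark \ref{R:Limit}.

Theorem \ref{T:Main} also determines the dual of $A^p(\Omega)$ and its isomorphism type.

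\begin{corollary}\label{C:Dual}
Let $\Omega$ and $p$ be as in Theorem \ref{T:Main}, and let $\frac1p+\frac1q=1$.
\begin{itemize}
\item[(i)] Under the pairing $\int_\Omega f\,\overline F\,J^{1-2/p}\,dV$, the dual of $A^p(\Omega)$ is, with equivalent norms, the space of holomorphic $F$ such that
\[
\int_\Omega|F|^qJ^{2-q}\,dV<\infty\quad(p>1),\qquad\quad\sup_\Omega\frac{|F|}{J}<\infty\quad(p=1).
\]
\item[(ii)] $A^p(\Omega)$ is isomorphic to $\ell^p$. In particular it has an unconditional basis.
\end{itemize}
\end{corollary}

The proof of Theorem \ref{T:Main} compares two exponential rates, both of which come from \eqref{E:KE}. The weight $J^{1-\lambda}$ has curvature $(\lambda-1)g$. In Section \ref{S:Decomp} this is used to split $\bP_\lambda$ into pieces that move supports a distance about $R$ and have $L^2$ norm $O(e^{-R\sqrt{2(\lambda-1)}})$. The metric has Ricci curvature $-1$, so volumes grow at most like $e^{R\sqrt{2n-1}}$. In Section \ref{S:Bounded} the passage from $L^2$ to $L^p$ costs this volume factor to the power $\frac1p-\frac12$. For $\lambda=\frac2p$, the rate lost is proportional to $\lambda-1$, while the rate gained is proportional to its square root. Neither sectional curvature nor injectivity radius enters, which is why the boundary may be arbitrary.

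Theorem \ref{T:None} is proved in Section \ref{S:None}. When $p>2$, every subspace of a finite-dimensional $\ell^p$ space can be approximated by the Bergman space of a punctured algebraic curve with a flat area form. Thin tubes around such curves are then chained together in $\C^2$.

Several lines of earlier work are relevant. The Bergman projection itself is bounded for $1<p<\infty$ on smoothly bounded strongly pseudoconvex domains and on important classes of finite type \cite{PhoSte,NRSW,McNSte}. Domains where this fails appear in \cite{Zey13,EdhMcN,BCEM}; see the survey \cite{ZeySurvey}. Chakrabarti, Edholm and McNeal \cite{CEM} showed how duality and approximation can then break down, and constructed substitute operators on rational Hartogs triangles. Closest in aim to the present paper is the monomial basis projection of Chakrabarti and Edholm \cite{ChaEdh}, studied further in \cite{BhaGeh}. It also depends on $p$, is defined on Reinhardt domains, and is shown in \cite{ChaEdh} to be bounded on monomial polyhedra. We know of no previous result that covers all bounded pseudoconvex domains in $\C^2$ for even one $p\ne2$.

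For $n=1$, $\bP_\lambda$ is the projection that Bers \cite{Bers} used for automorphic forms, and on the ball it is one of the projections of Forelli and Rudin \cite{ForRud}. Those cases rest on explicit kernels. Exponential decay of kernels has been derived from a spectral gap for weights on $\C^n$ \cite{Christ,Delin} and for high powers of a line bundle under bounded geometry \cite{LuZel,MaMar}. Playing finite propagation speed against volume growth is the method of Cheeger, Gromov and Taylor \cite{CGT,Taylor}. The first step in Section \ref{S:None} is the complex version of the theorem of Pellikaan, Shen and van Wee \cite{PSW} that every linear code comes from a curve.

\section{Notation}\label{S:Notation}

Lebesgue measure is $dV$ on $\C^n$ and $dA$ on $\C$, and $\D$ is the unit disc. The space $\C^N$ with the $p$-norm is $\ell^p_N$. The exponent conjugate to $r$ is $r'$.

Give $\Omega$ the Riemannian metric $|v|^2=2\sum g_{j\bar k}v^j\bar v^k$. It is complete, has real dimension $2n$, and by \eqref{E:KE} has Ricci curvature $-1$. Its Laplacian is $\Delta=2\sum g^{j\bar k}\partial_j\partial_{\bar k}$, and its volume is a constant multiple of
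\[
d\nu:=J\,dV.
\]
Distances and balls $B(x,R)$ in $\Omega$ refer to this metric, and $\avg$ denotes an average with respect to $\nu$.

For $\lambda>1$ put $|f|_\lambda=|f|\,J^{-\lambda/2}$. For $1\le r\le\infty$, let $L^r_\lambda$ be the space with norm
\[
\|f\|_r=\big\|\,|f|_\lambda\big\|_{L^r(\nu)},
\]
and let $A^r_\lambda$ be its holomorphic subspace. The spaces $L^r_\lambda$ and $L^{r'}_\lambda$ are paired by $\langle f,k\rangle=\int_\Omega f\bar k\,J^{1-\lambda}dV$. The operator $\bP_\lambda$ is the orthogonal projection of $L^2_\lambda$ onto $A^2_\lambda$. If $\K_\lambda$ is its kernel, then
\begin{equation}\label{E:Kernel}
\bP_\lambda f(z)=\int_\Omega\K_\lambda(z,w)f(w)J(w)^{1-\lambda}\,dV(w)=\langle f,\K_\lambda(\cdot,z)\rangle,
\end{equation}
and this formula defines $\bP_\lambda f$ for any $f$ that makes the integral converge absolutely. The reason for the choice of $\lambda$ in Theorem \ref{T:Main} is that
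\begin{equation}\label{E:Unweighted}
L^p_{2/p}=L^p(\Omega)\quad\text{with equal norms}.
\end{equation}

In Sections \ref{S:Decomp} and \ref{S:Bounded}, $\lambda>1$ is fixed and
\[
a:=\sqrt{2(\lambda-1)},\qquad b:=\sqrt{2n-1}.
\]
The constants implied there by $\lesssim$ and $\approx$ depend only on $n$, $\lambda$ and the exponent $r$.

\section{Decomposing the projection}\label{S:Decomp}

\subsection{Local averages}

The Bishop--Gromov comparison theorem, in dimension $2n$ with Ricci curvature at least $-1$, gives
\begin{equation}\label{E:Volume}
\nu(B(x,R))\lesssim e^{bR}\,\nu\big(B(x,\tfrac12)\big),\qquad x\in\Omega,\ R\ge\tfrac12.
\end{equation}
In particular, intersecting balls with radii in $[\frac12,2]$ have comparable volumes. Fubini's theorem then shows that for $u\ge0$ and $\rho\in\{1,2\}$,
\begin{equation}\label{E:Fubini}
\int_\Omega\Big(\avg_{B(x,\rho)}u\Big)\,d\nu(x)\approx\int_\Omega u\,d\nu.
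\end{equation}
Define
\[
Mf(x)=\Big(\avg_{B(x,1)}|f|_\lambda^2\Big)^{1/2}.
\]

\begin{lemma}\label{L:Average}
The operator $M$ has the following properties.
\begin{itemize}
\item[(i)] $\|Mf\|_{L^r(\nu)}\lesssim\|f\|_r$ for $2\le r\le\infty$.
\item[(ii)] $\int_\Omega|f|_\lambda|k|_\lambda\,d\nu\lesssim\int_\Omega Mf\cdot Mk\,d\nu$.
\item[(iii)] If $f$ is holomorphic, then $\|Mf\|_{L^r(\nu)}\approx\|f\|_r$ for $1\le r\le\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from \eqref{E:Fubini}, by the Jensen and Cauchy--Schwarz inequalities respectively.

For (iii) we use the mean value inequality of Li and Schoen \cite{LiSch}: on a complete $m$-manifold with Ricci curvature at least $-1$, a nonnegative subharmonic function is bounded at each point by $C_m$ times its average over the unit ball about that point.

Let $u=(|f|^2+\epsilon)^{1/2}J^{-\lambda/2}$. Since $\log(|f|^2+\epsilon)$ is plurisubharmonic and $\Delta\log J=2n$,
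\[
\Delta u\ge u\,\Delta\log u\ge-n\lambda u.
\]
So $u(x)e^{t\sqrt{n\lambda}}$ is subharmonic on the product $\Omega\times\R$. The unit ball about $(x,0)$ contains $B(x,\frac12)\times(-\frac12,\frac12)$ and lies in $B(x,1)\times(-1,1)$. Apply the mean value inequality and \eqref{E:Volume}, and let $\epsilon\to0$, to get
\[
|f|_\lambda(x)\lesssim\avg_{B(x,1)}|f|_\lambda.
\]
Using this at $x$, and then at every point of $B(x,1)$, gives
\[
|f|_\lambda(x)\lesssim Mf(x)\lesssim\avg_{B(x,2)}|f|_\lambda.
\]
Now (iii) follows from Jensen's inequality and \eqref{E:Fubini}.
\end{proof}

\subsection{The spectral gap}

Let $L=2\dbar^*\dbar$ be the nonnegative self-adjoint operator on $L^2_\lambda$ associated to the closed form
\[
Q(u)=2\int_\Omega|\dbar u|_g^2\,J^{1-\lambda}\,dV,\qquad|\dbar u|_g^2=\sum g^{j\bar k}\,\partial_{\bar k}u\,\overline{\partial_{\bar j}u},
\]
on its maximal domain. The null space of $L$ is $A^2_\lambda$.

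\begin{lemma}\label{L:Gap}
The spectrum of $L$ lies in $\{0\}\cup[a^2,\infty)$.
\end{lemma}

\begin{proof}
We use H\"ormander's theorem \cite{Hor} in the form given in \cite{Dem}. If $\psi$ is smooth and strictly plurisubharmonic on a pseudoconvex domain and $\alpha$ is a $\dbar$-closed $(0,1)$-form, there is a solution of $\dbar v=\alpha$ with
\[
\int|v|^2e^{-\psi}\,dV\le\int\sum\psi^{j\bar k}\alpha_{\bar k}\overline{\alpha_{\bar j}}\;e^{-\psi}\,dV,
\]
provided the right side is finite. Here $(\psi^{j\bar k})$ is the inverse of the complex Hessian.

Take $\psi=(\lambda-1)\log J$, whose Hessian is $(\lambda-1)g$, and $\alpha=\dbar u$ with $u$ in the domain of $Q$. Then $u-v\in A^2_\lambda$, so
\[
\|u-\bP_\lambda u\|_2^2\le\|v\|_2^2\le\frac{Q(u)}{2(\lambda-1)}.\qedhere
\]
\end{proof}

\subsection{Pieces with finite propagation}

The operator $L$ equals $-\Delta$ plus terms of first order, and the metric is complete. Hence $L$ is essentially self-adjoint on $C_c^\infty(\Omega)$, and its wave equation has propagation speed one: $\cos(t\sqrt L)f$ is supported within distance $|t|$ of the support of $f$ \cite{Chernoff,CGT}.

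Let $\Phi$ be an even entire function of exponential type at most $R$ that is bounded on $\R$. Then
\begin{equation}\label{E:Support}
\Phi(\sqrt L)f\ \text{is supported within distance $R$ of the support of $f$}.
\end{equation}
Indeed, choose an even Schwartz function $\sigma$ with $\sigma(0)=1$ and Fourier transform supported in $[-1,1]$. By the Paley--Wiener theorem, $\Phi(s)\sigma(\epsilon s)$ is an integral of the functions $\cos(ts)$ over $|t|\le R+\epsilon$. The corresponding operators converge strongly to $\Phi(\sqrt L)$ as $\epsilon\to0$.

\begin{proposition}\label{P:Pieces}
There are operators $T_0,T_1,T_2,\dots$ on $L^2_\lambda$ such that
\begin{equation}\label{E:Sum}
\bP_\lambda=I+\sum_{R=0}^\infty T_R
\end{equation}
in operator norm, and
\begin{itemize}
\item[(i)] $\|T_Rf\|_2\le4e^{-aR}\|f\|_2$;
\item[(ii)] $T_Rf$ is supported within distance $R+1$ of the support of $f$;
\item[(iii)] $\langle f,T_Rk\rangle=0$ for every $k\in C^\infty_c(\Omega)$ and every holomorphic $f$ on $\Omega$.
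\end{itemize}
\end{proposition}

\begin{proof}
Consider the classical continuous analogue of the Chebyshev polynomials,
\[
\Phi_R(s)=\frac{\cos\big(R\sqrt{s^2-a^2}\big)}{\cosh(aR)}.
\]
This is an even entire function of exponential type $R$, bounded on $\R$. It satisfies $\Phi_R(0)=1$, and $|\Phi_R(s)|\le2e^{-aR}$ for $s\ge a$. Lemma \ref{L:Gap} therefore gives
\[
\big\|\Phi_R(\sqrt L)-\bP_\lambda\big\|\le2e^{-aR}.
\]
Set $T_R=(\Phi_{R+1}-\Phi_R)(\sqrt L)$. Since $\Phi_0=1$, both \eqref{E:Sum} and (i) follow. Part (ii) is \eqref{E:Support}.

The function $\Psi(s)=s^{-2}(\Phi_{R+1}(s)-\Phi_R(s))$ is also even, entire, bounded on $\R$ and of type at most $R+1$. Let $k'=\Psi(\sqrt L)k$. It has compact support, by \eqref{E:Support} and completeness. It lies in the domain of every power of $L$, so it is smooth. As $T_Rk=Lk'$ and $\dbar f=0$, an integration by parts proves (iii).
\end{proof}

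\section{The case $p\le2$: $L^p$ boundedness}\label{S:Bounded}

\subsection{Admissible exponents}

We prove a statement for every $\lambda>1$ and specialize afterwards.

\begin{definition}
Call $r\in[1,\infty]$ $\lambda$-admissible if $b\left|\frac12-\frac1r\right|<a$, that is, if
\begin{equation}\label{E:Admissible}
(2n-1)\Big(1-\frac2r\Big)^2<8(\lambda-1).
\end{equation}
\end{definition}

Note that $r$ is $\lambda$-admissible exactly when $r'$ is. Let $L_c^\infty$ denote the bounded measurable functions with compact support in $\Omega$.

\begin{proposition}\label{P:Summable}
Let $r$ be $\lambda$-admissible and $f\in L^\infty_c$. Then
\[
\sum_{R=0}^\infty\|MT_Rf\|_{L^r(\nu)}<\infty.
\]
If $r\ge2$, the sum is $\lesssim\|f\|_r$.
\end{proposition}

\begin{proof}
Lemma \ref{L:Average}(i) and Proposition \ref{P:Pieces}(i) give
\begin{equation}\label{E:Two}
\|MT_Rf\|_{L^2(\nu)}\lesssim e^{-aR}\|f\|_2.
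\end{equation}
On $B(x,1)$, the function $T_Rf$ is unchanged if $f$ is set to zero outside $B(x,R+3)$. By \eqref{E:Volume},
\[
MT_Rf(x)\le4e^{-aR}\left(\frac{\nu(B(x,R+3))}{\nu(B(x,1))}\right)^{1/2}\|f\|_\infty\lesssim e^{(b/2-a)R}\|f\|_\infty.
\]
The Marcinkiewicz theorem, applied to the sublinear operator $MT_R$, yields
\[
\|MT_Rf\|_{L^r(\nu)}\lesssim e^{\left(b\left(\frac12-\frac1r\right)-a\right)R}\|f\|_r,\qquad2\le r\le\infty.
\]
These bounds are summable when $r$ is $\lambda$-admissible.

Now let $r<2$. There are $x_0$ and $c$, depending on $f$, such that $MT_Rf$ vanishes outside $B(x_0,R+c)$. H\"older's inequality, \eqref{E:Volume} and \eqref{E:Two} bound $\|MT_Rf\|_{L^r(\nu)}$ by $C_f\,e^{(b(\frac1r-\frac12)-a)R}$, which is again summable.
\end{proof}

\subsection{Mapping properties of $\bP_\lambda$}

Unit balls may have arbitrarily small volume, so we cannot assume that $A^r_\lambda\subset A^2_\lambda$, even for $r<2$. That $\bP_\lambda$ fixes $A^r_\lambda$ is therefore part of what must be proved.

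\begin{theorem}\label{T:General}
Let $\lambda>1$ and let $r$ be $\lambda$-admissible. The integral \eqref{E:Kernel} converges absolutely for $f\in L^r_\lambda$, and $\bP_\lambda$ is a projection of $L^r_\lambda$ onto $A^r_\lambda$. Its norm is bounded in terms of $n$, $\lambda$ and $r$.
\end{theorem}

\begin{proof}
First let $f\in L^\infty_c$. If $r\ge2$, then Lemma \ref{L:Average}, \eqref{E:Sum} and Proposition \ref{P:Summable} give
\[
\|\bP_\lambda f\|_r\lesssim\|M\bP_\lambda f\|_{L^r(\nu)}\le\|Mf\|_{L^r(\nu)}+\sum_R\|MT_Rf\|_{L^r(\nu)}\lesssim\|f\|_r.
\]
If $r<2$, apply this with $r'$. For every $k\in L^\infty_c$,
\[
|\langle\bP_\lambda f,k\rangle|=|\langle f,\bP_\lambda k\rangle|\lesssim\|f\|_r\|k\|_{r'}.
\]
So in all cases, including $r=1$,
\begin{equation}\label{E:Compact}
\|\bP_\lambda f\|_r\lesssim\|f\|_r,\qquad f\in L^\infty_c.
\end{equation}

Let $z$ range over a compact subset of $\Omega$. Choose a smooth radial function $\theta\ge0$ on $\C^n$ with small support and integral $1$, and put $k_z(w)=\theta(w-z)J(w)^{\lambda-1}$. Then $\langle f,k_z\rangle=f(z)$ for every holomorphic $f$. Consequently $\K_\lambda(\cdot,z)=\bP_\lambda k_z$, and \eqref{E:Compact} shows that $\|\K_\lambda(\cdot,z)\|_{r'}$ is locally bounded in $z$. Thus \eqref{E:Kernel} converges absolutely on $L^r_\lambda$.

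Given $f\in L^r_\lambda$, take $f_j\in L^\infty_c$ with $|f_j|\le|f|$ and $f_j\to f$ almost everywhere. The holomorphic functions $\bP_\lambda f_j$ are locally uniformly bounded and converge pointwise to $\bP_\lambda f$. So $\bP_\lambda f$ is holomorphic, and Fatou's lemma extends \eqref{E:Compact} to $f$.

Finally let $f\in A^r_\lambda$. By Lemma \ref{L:Average}(ii), (iii) and Proposition \ref{P:Summable},
\[
\sum_R\int_\Omega|f|_\lambda|T_Rk_z|_\lambda\,d\nu\lesssim\|f\|_r\sum_R\|MT_Rk_z\|_{L^{r'}(\nu)}<\infty.
\]
The series \eqref{E:Sum} may therefore be paired with $f$ term by term. Proposition \ref{P:Pieces}(iii) gives
\[
\bP_\lambda f(z)=\langle f,\bP_\lambda k_z\rangle=\langle f,k_z\rangle+\sum_R\langle f,T_Rk_z\rangle=f(z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
The case $p=2$ is trivial. For $p<2$ take $\lambda=\frac2p$ and $r=p$, and recall \eqref{E:Unweighted}. Condition \eqref{E:Admissible} becomes
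\[
(2n-1)\Big(\frac2p-1\Big)<8,\qquad\text{that is,}\qquad p>\frac{4n-2}{2n+7}.
\]
The last fraction is less than $1$ when $n\le4$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{C:Dual}]
Both parts are trivial for $p=2$. Let $p<2$ and $\lambda=\frac2p$.

(i) The space described is $A^q_\lambda$. By \eqref{E:Compact} and density,
\[
\langle\bP_\lambda f,k\rangle=\langle f,\bP_\lambda k\rangle
\]
for $f\in L^\infty_c$ and $k\in L^\infty_c$. Truncating $k$ as in the proof of Theorem \ref{T:General} extends this identity to $k\in L^q_\lambda$, and continuity then extends it to $f\in L^p_\lambda$.

A functional on $A^p(\Omega)$ has the form $\langle\cdot,k\rangle$ for some $k\in L^q_\lambda$ of the same norm. It is therefore also represented by $F=\bP_\lambda k\in A^q_\lambda$. Conversely, let $F\in A^q_\lambda$. Then $\langle f,F\rangle=\langle\bP_\lambda f,F\rangle$ for all $f\in L^p_\lambda$, so $\|F\|_q$ is at most $\|\bP_\lambda\|$ times the norm of the functional that $F$ induces on $A^p(\Omega)$.

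(ii) The argument is that of Lindenstrauss and Pe{\l}czy\'nski \cite{LinPel}. The unit ball of $A^p(\Omega)$ is equicontinuous on compact sets, and $\Omega$ has finite volume. Hence $\Omega$ has a countable partition whose averaging operator $E$ satisfies
\[
\|Ef-f\|_p\le\frac{\|f\|_p}{2\|\bP_\lambda\|},\qquad f\in A^p(\Omega).
\]
The range of $E$ is isometric to $\ell^p$, and $\bP_\lambda E$ is invertible on $A^p(\Omega)$. So $A^p(\Omega)$ is isomorphic to a complemented subspace of $\ell^p$. Every infinite-dimensional such subspace is isomorphic to $\ell^p$ \cite{Pel}.
\end{proof}

\begin{remark}
The map $(\zeta,w)\mapsto(\zeta e^{w/\gamma},e^w)$ is a covering of $\h_\gamma$ by $\D\times\{\operatorname{Re}w<0\}$. It follows that on $\h_\gamma$
\[
J=\frac{|z_2|^{2/\gamma-2}}{\big(|z_2|^{2/\gamma}-|z_1|^2\big)^2\,(\log|z_2|)^2}.
\]
For $1\le p\le2$, the projections $\bP_{2/p}$ are bounded on $L^p(\h_\gamma)$ uniformly in $\gamma$, rational or not.
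\end{remark}

\begin{remark}\label{R:Limit}
The restriction on the dimension cannot be lifted by improving the constant in \eqref{E:Admissible}. On the unit ball, $J=c_n(1-|z|^2)^{-n-1}$, so $A^r_\lambda=\{0\}$ when $\lambda r(n+1)\le2n$. For $n\ge2$ this happens at $\lambda=\frac{n+2}{n+1}$, $r=\frac{2n}{n+2}$, and $\bP_\lambda$ is then unbounded on $L^r_\lambda$. Hence the factor $\frac8{2n-1}$ in the condition $(1-\frac2r)^2<\frac8{2n-1}(\lambda-1)$ cannot be replaced by anything larger than $\frac{4(n+1)}{n^2}$. We have no counterexample to Theorem \ref{T:Main} in the remaining range.
\end{remark}

\section{The case $p>2$: non-existence of projections}\label{S:None}

Fix $2<p<\infty$ and a number $\Lambda\ge1$, and put $\eta=1/(50\Lambda)$.

It is classical that the subspaces of the spaces $\ell^p_N$ are not uniformly complemented \cite{Murray,Sobczyk}. Choose $X\subset\ell^p_N$ such that
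\begin{equation}\label{E:BadX}
\text{no projection of $\ell^p_N$ onto $X$ has norm at most $48\Lambda$.}
\end{equation}
Then $k:=\dim X\ge3$. Condition \eqref{E:BadX} is open in the Grassmannian, so we may also assume that the $N$ coordinate functionals are pairwise linearly independent on $X$.

\subsection{Flat curves}

Let $C$ be a compact Riemann surface of genus $\mathfrak g$ and $Z\subset C$ a finite set. Call a measure $\mu$ on $C\setminus Z$ {\it flat} if in every chart it is $e^{-\varphi}dA$ with $\varphi$ harmonic. Say that it has {\it exponent} $\beta$ at a point of $Z$ if, in a coordinate $\zeta$ centered there, $-\varphi-\beta\log|\zeta|$ extends harmonically.

Any real exponents with sum $4\mathfrak g-4$ are realized by a flat measure; compare \cite{Troyanov}. To see this, multiply the area form $|\omega|^2$ of a meromorphic $1$-form by the exponential of a harmonic function with suitable logarithmic poles. Such a function exists whenever the coefficients of its poles sum to zero.

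Near a point of exponent $\beta$, a holomorphic function is in $L^p(\mu)$ exactly when its Laurent series contains only powers $\zeta^j$ with $pj+\beta>-2$. In particular:
\begin{itemize}
\item for $-2<\beta\le p-2$, the condition is that the singularity be removable;
\item for $\beta=p$, the condition is that it be at most a simple pole.
\end{itemize}
Because $p>2$, the first range contains exponents of both signs. The construction depends on this.

\begin{lemma}\label{L:Curve}
There are a compact Riemann surface $C$, a finite set $Z$ and a flat measure $\mu$ on $C\setminus Z$ with the following properties. The space $A:=A^p(C\setminus Z,\mu)$ consists of meromorphic functions on $C$, and is unchanged if $Z$ is enlarged by finitely many points. There are a linear isomorphism $e:A\to X$ and a linear map $I:\ell^p_N\to L^p(\mu)$ such that
\[
\|e\|\le2,\qquad\|I\|\le2,\qquad\|f-Ief\|_{L^p(\mu)}\le\eta\|ef\|\quad(f\in A).
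\]
\end{lemma}

\begin{proof}
The coordinate functionals on $X$ define distinct points $a_1,\dots,a_N$ of the projective space $\mathbb P^{k-1}$ whose linear forms are the elements of $X$. By Bertini's theorem, $k-2$ general hypersurfaces of large degree through these points meet in a smooth curve $C$. A smooth complete intersection of positive dimension is connected and projectively normal \cite[Exercise II.8.4]{Har}. Hence $H^0(C,\mathcal O(1))=X$.

Choose $\xi\in X$ whose divisor $D$ on $C$ is reduced and avoids the $a_i$. The meromorphic functions with at most simple poles on $D$, and no other poles, are the quotients $x/\xi$ with $x\in X$. Define $e(x/\xi)=x$, and note that $(x/\xi)(a_i)=x_i/\xi_i$.

Let $Z$ consist of the $a_i$, the points of $D$, and $m$ further points. Let $\mu_0$ be a flat measure with exponent $-2$ at each $a_i$, exponent $p$ on $D$, and exponent
\[
\beta_*=\frac{4\mathfrak g-4+2N-p\deg D}{m}
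\]
at the further points. Take $m$ so large that $-2<\beta_*<p-2$.

Near $a_i$ the density of $\mu_0$ is $(\kappa_i+o(1))|\zeta|^{-2}$ with $\kappa_i>0$. Put $c_i=2\pi\kappa_i|\xi_i|^{-p}$. Let $\psi$ be harmonic on $C$, apart from a pole $c_i\log|\zeta|$ at each $a_i$ and a pole $-\frac1m(\sum c_i)\log|\zeta|$ at each of the further points. For small $\delta>0$ define
\[
\mu=\delta\,e^{\delta\psi}\mu_0.
\]
This measure is flat. Its exponents on $D$ equal $p$, and all its other exponents lie in $(-2,p-2)$. So $A=\{x/\xi:x\in X\}$, and additional punctures, which have exponent $0$, do not change $A$.

Fix small disjoint coordinate discs $O_i$ about the $a_i$, and let $Ix=\sum_i(x_i/\xi_i)\mathbf 1_{O_i}$. As $\delta\to0$,
\[
\mu(O_i)\longrightarrow\frac{2\pi\kappa_i}{c_i}=|\xi_i|^p,
\]
so $I$ is nearly isometric. For $f\in A$, the function $f-Ief$ vanishes at each $a_i$. Hence $\int|f-Ief|^pe^{\delta\psi}d\mu_0$ stays bounded, and $\|f-Ief\|_{L^p(\mu)}\to0$. Since $A$ is finite-dimensional, all three estimates hold for small $\delta$.
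\end{proof}

\subsection{Thin tubes}\label{SS:Tubes}

Choose generators $z_1,z_2$ of the function field of $C$, related by an irreducible polynomial equation $h(z_1,z_2)=0$. For a sufficiently large finite set $E\subset\C$, the surface $\Sigma=z_1^{-1}(\C\setminus E)$ has these properties:
\begin{itemize}
\item it avoids $Z$, and $z_1$ makes it a finite unbranched covering of $\C\setminus E$;
\item $(z_1,z_2)$ identifies it with $\{h=0\}\cap\big((\C\setminus E)\times\C\big)$, and $\partial h/\partial z_2\ne0$ on it;
\item each $f\in A$ is the restriction of a polynomial $R_f$ in $z_2$ whose coefficients are rational in $z_1$ with poles in $E\cup\{\infty\}$, and $R_f$ depends linearly on $f$.
\end{itemize}
Let $G=\Delta_0\setminus H$. Here $\Delta_0$ is a large open disc, and $H\subset\Delta_0$ is a union of small disjoint closed discs, one centered at each point of $E$. The surface $\Sigma_G=z_1^{-1}(G)$ is connected.

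\begin{lemma}\label{L:Q}
If $G$ is large enough, $e$ extends to a linear map $e_G:A^p(\Sigma_G,\mu)\to X$ with $\|e_G\|\le3$.
\end{lemma}

\begin{proof}
Fix $k$ points of $\Sigma$ at which the evaluations form a basis of $A^*$. Let $e_Gf=e\tilde f$, where $\tilde f\in A$ agrees with $f$ at these points. Suppose that the bound failed for a sequence of sets $G$ exhausting $\C\setminus E$. Montel's theorem and Fatou's lemma would give $f\in A^p(\Sigma,\mu)=A$ with $\|f\|\le1$ and $\|ef\|\ge3$. This contradicts $\|e\|\le2$.
\end{proof}

Fix such a $G$. After an affine change of $z_1$, the disc $\Delta_0$ may be any prescribed disc with closure in $\D$. After scaling $z_2$, we may assume that $|z_2|<\frac12$ on the part of $\Sigma$ lying over $\D\setminus H$. Write $\mu=e^{-\varphi}dA(z_1)$, with $\varphi$ harmonic on $\Sigma$.

For small $\epsilon_0>0$, the volume-preserving map
\[
(t,w)\mapsto(z_1(t),z_2(t)+w),\qquad t\in\Sigma,\quad z_1(t)\in\D\setminus H,\quad|w|<2\epsilon_0,
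\]
gives coordinates on a neighborhood of the curve in $(\D\setminus H)\times\D$. On this neighborhood $|h|$ is comparable to $|w|$, and off it $|h|$ is bounded below. For small $\epsilon>0$ define
\[
W=\begin{cases}\max\big(\epsilon^{-2}|w|^2e^{\varphi(t)},\ \epsilon^{-3}|h|^4\big)&\text{on this neighborhood},\\ \epsilon^{-3}|h|^4&\text{elsewhere in }(\D\setminus H)\times\D.\end{cases}
\]
The second entry of the maximum dominates where $|w|\ge\epsilon_0$. So $W$ is bounded, continuous and logarithmically plurisubharmonic, and it vanishes on $\Sigma$. The second entry is $O(\epsilon)$ where the first is at most $2$. Hence
\begin{equation}\label{E:Tube}
\{W<c\}=\{|w|^2<c\,\epsilon^2e^{-\varphi(t)}\},\qquad\tfrac12\le c\le2.
\end{equation}

\begin{proposition}\label{P:Block}
There are $\epsilon,\kappa>0$ with the following property. Let $\chi(z_1)$ be a polynomial with $|\chi-1|\le\kappa$ on $\Delta_0$. Let $\Omega\subset(\D\setminus H)\times\D$ be an open set whose part over $G$ is
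\[
U=\{(z_1,z_2)\in G\times\D:|\chi|^2W<1\}.
\]
Suppose that
\begin{equation}\label{E:Outside}
\int_{\Omega\setminus U}|\chi R_f|^p\,dV\le\pi\epsilon^2\eta^p\|ef\|^p,\qquad f\in A.
\end{equation}
Then no projection of $L^p(\Omega)$ onto $A^p(\Omega)$ has norm at most $\Lambda$.
\end{proposition}

\begin{proof}
Divide Lebesgue measure on $\Omega$ by $\pi\epsilon^2$; this does not affect the norm of a projection. Take $\kappa$ so small that $\frac12\le|\chi|^2\le2$ on $\Delta_0$. By \eqref{E:Tube}, $U$ is a bundle of discs centered on $\Sigma_G$, and the bundle map $(t,w)\mapsto t$ sends the normalized measure to $|\chi|^{-2}\mu$.

For $x\in\ell^p_N$, let $\tilde Ix$ equal $(Ix)(t)$ on $U$ and $0$ on $\Omega\setminus U$. For $F\in A^p(\Omega)$, let $\tilde eF=e_G(F|_{\Sigma_G})$. Then $\|\tilde I\|\le4$. By the sub-mean value property on the discs, $\|\tilde e\|\le6$.

For $f\in A$ put $F_f=\chi R_f$, a bounded holomorphic function on $\Omega$. On $U$, the difference $F_f-f(t)$ is uniformly $O(\epsilon+\kappa)\|ef\|$, and $\mu(\Sigma_G)<\infty$. So Lemma \ref{L:Curve} and \eqref{E:Outside} give, for small $\epsilon$ and $\kappa$,
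\[
\|F_f-\tilde Ief\|\le4\eta\|ef\|,\qquad\|\tilde eF_f-ef\|=\|e_G((\chi-1)f)\|\le\eta\|ef\|.
\]

Suppose that $P$ is a projection onto $A^p(\Omega)$ with $\|P\|\le\Lambda$. Then $T=\tilde eP\tilde I$ maps $\ell^p_N$ into $X$, and $\|T\|\le24\Lambda$. For $x=ef\in X$ we have $PF_f=F_f$, so
\[
\|Tx-x\|\le\|\tilde eP(\tilde Ief-F_f)\|+\|\tilde eF_f-ef\|\le(24\Lambda+1)\eta\|x\|\le\tfrac12\|x\|.
\]
Thus $(T|_X)^{-1}T$ is a projection onto $X$ of norm at most $48\Lambda$, contrary to \eqref{E:BadX}.
\end{proof}

\subsection{Joining the tubes}

\begin{proof}[Proof of Theorem \ref{T:None}]
First let $n=2$. For $j\ge1$ put
\[
\Delta_j=\{|z_1-2^{-j}|<2^{-j-3}\},\qquad V_j=\{|\operatorname{Re}z_1-2^{-j}|<2^{-j-2}\}.
\]
The vertical strips $V_j$ have disjoint closures. Carry out the construction above with $\Lambda=j$ and $\Delta_0=\Delta_j$, and attach the index $j$ to the resulting objects.

The compact set $\overline{\Delta_j}\cup[0,1]\cup(\overline\D\setminus V_j)$ has connected complement. Consider the function on it that equals $1$ on $\overline{\Delta_j}$, equals $0$ off $V_j$, and is linear on the two remaining segments. By Mergelyan's theorem it is a uniform limit of polynomials. So there is a polynomial $\chi_j$ such that:
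\begin{itemize}
\item $|\chi_j-1|\le\kappa_j$ on $\Delta_j$;
\item $|\chi_j|^2W_j<\frac12$ on $(\D\setminus V_j)\times\D$;
\item for $f\in A_j$, the integral of $|\chi_jR_f|^p$ over $(\D\setminus V_j)\times\D$ is at most half the right side of \eqref{E:Outside}.
\end{itemize}
Next let $S_j=\{2^{-j-1}<\operatorname{Re}z_1<2^{-j},\ |\operatorname{Im}z_1|<s_j\}$, and
\[
B=\bigcup_j(\Delta_j\cup S_j)\setminus\bigcup_jH_j.
\]
Each $V_j$ meets at most two of the rectangles. We may therefore choose the $s_j>0$ so small that $B\subset\D$ and, for $f\in A_j$, the integral of $|\chi_jR_f|^p$ over $\big((B\cap V_j)\setminus\Delta_j\big)\times\D$ is also at most half the right side of \eqref{E:Outside}.

Define
\[
\Omega_0=\big\{(z_1,z_2)\in B\times\D:\ |\chi_j(z_1)|^2W_j(z_1,z_2)<1\ \text{for all }j\big\}.
\]
Near any point of $B\times\D$, at most one of the functions $|\chi_j|^2W_j$ exceeds $\frac12$. So $\sup_j\max(|\chi_j|^2W_j,\frac12)$ is continuous and plurisubharmonic on the pseudoconvex set $B\times\D$, and $\Omega_0$ is a bounded pseudoconvex open set. Its part over $G_j$ is the connected tube $U_j$.

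All the $U_j$ lie in one component of $\Omega_0$. Indeed, start at a point of $\Sigma_j$ over a real point of $G_j$ close to $b\Delta_j$. Lift to $\Sigma_j$ the real segment running outward from that point to the edge of $V_j$. Since $W_j=0$ along the lift, it stays in $\Omega_0$. This can be done on either side of $\Delta_j$, except on the right of $\Delta_1$, where it is not needed. Over the closed real segment between $V_{j+1}$ and $V_j$, the fibers of $\Omega_0$ are all of $\D$. Thus $U_j$ is joined to $U_{j+1}$.

Let $\Omega$ be this component. It satisfies the hypotheses of Proposition \ref{P:Block} with $\Lambda=j$ for every $j$. Hence no projection of $L^p(\Omega)$ onto $A^p(\Omega)$ is bounded.

For $n>2$ take $\Omega\times\D^{n-2}$. A bounded projection there would give one on $\Omega$: apply it to functions of $(z_1,z_2)$ alone, and then average over $\D^{n-2}$.
\end{proof}

\end{document}
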